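\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\vL{\vec{L}}
\def\vf{\vec{f}}
\def\e{\varepsilon}
\def\1{\mathbf{1}}
\def\cost{\operatorname{cost}}
\def\hmin{\underline{h}}
\def\hmax{\overline{h}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{An explicit scaling limit for the longest cycle in a supercritical random digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\vL_{c,n}$ be the length of a longest directed cycle in $D_{n,c/n}$. Anastos and Frieze proved that $\vL_{c,n}/n$ converges if $c$ is sufficiently large. We prove convergence for every $c>1$, give an explicit variational formula for the limit $\vf(c)$, and bound the error by a negative power of $n$. The formula gives $\vf(1+\e)=2\e^2+O(\e^3)$, so just above the phase transition a longest cycle covers half of the giant strong component.
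\end{abstract}

\section{Introduction}
Let $D_{n,p}$ be the digraph on $[n]$ in which each ordered pair of distinct vertices is an edge with probability $p$, independently of the others. We study the length $\vL_{c,n}$ of its longest directed cycle when $p=c/n$. Krivelevich, Lubetzky and Sudakov \cite{KLS} showed that w.h.p.\ this cycle misses only $(2+\e_c)e^{-c}n$ vertices, where $\e_c\to0$ as $c\to\infty$. Anastos and Frieze proved that for sufficiently large $c$ the longest cycle has a scaling limit, first in $G_{n,p}$ \cite{AF1} and then in $D_{n,p}$ \cite{AF2}. For $G_{n,p}$, Anastos \cite{A1} extended this to $c\ge20$, and Anastos, Erde, Kang and Pfenninger \cite{AEKP} proved a central limit theorem in that range. Convergence is expected for every $c>1$; see Alon, Krivelevich and Lubetzky \cite{AKL}. To our knowledge \cite{AF2} is the best previous result on convergence in $D_{n,p}$. For $c=1+\e$ with $\e$ small, a bound of Anastos \cite{A2} and McDiarmid's coupling \cite{McD} give $\vL_{c,n}\ge1.581\e^2n$ w.h.p., while the giant strong component has about $4\e^2n$ vertices \cite{K,LS}.

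Here we determine the limit for all $c>1$. Put $g(x)=1-e^{-cx}$ and let $\theta=\theta(c)$ be the largest solution of $g(\theta)=\theta$. For $x,a\ge0$ let
\begin{equation}\label{H}
H(x,a)=\sup_{b\ge0}\{a(1-e^{-b})-xb\}=
\begin{cases}a-x+x\log(x/a)&x<a,\\0&x\ge a,\end{cases}
\end{equation}
where $0\log0=0$. If $x=ae^{-b}$ with $b\geq 0$, then the supremum is attained at $b$. The limit will be
\begin{equation}\label{f}
\vf(c)=\inf\left\{\sum_{k=1}^{\ell}H(x_k,g(x_{k-1})):\ \ell\ge1,\ \theta=x_0\ge x_1\ge\dots\ge x_\ell=0\right\}.
\end{equation}

The proof in \cite{AF2} rests on a large, well connected subdigraph whose complement falls into small pieces, and this needs $c$ to be large. We compare $\vL_{c,n}$ with the optimum of a linear program instead. Throughout, $c_0>1$ is an arbitrary constant and $c\le c_0$, except in the appendix. Implicit constants depend only on $c_0$. We write $x_+=\max\{x,0\}$ and set
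\[
\omega=\lceil n^{1/104}\rceil,\qquad m=\omega^8,\qquad \zeta=3\omega^{-5}\log n.
\]

\noindent{\bf Height functions.} A \emph{height function} $h$ on a digraph $D$ gives each vertex $v$ two coordinates $h^-(v),h^+(v)\in\{0,1,\dots,m\}$, such that $h^+(u)\le h^-(v)$ for every edge $(u,v)$. Let
\[
\cost(h)=\sum_v\big(1+h^-(v)-h^+(v)\big)_+,\qquad W(D)=\min_h\cost(h).
\]
We call $h$ \emph{optimal} if it attains the minimum. Our first theorem reduces the problem to estimating $W$.

\begin{theorem}\label{th1}
\begin{enumerate}[(a)]
\item In any digraph $D$, a family of vertex disjoint cycles covers at most $W(D)$ vertices, and a path has at most $W(D)+m$ vertices.
\item With probability $1-o(e^{-\sqrt n})$ we have $\vL_{c+\zeta,n}\ge \E W(D_{n,c/n})-O(n/\omega)$.
\end{enumerate}
\end{theorem}

Evaluating $\E W$ then gives the main result.

\begin{theorem}\label{limit}
The function $\vf$ in \eqref{f} is continuous on $[1,\infty)$, and the following hold.
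\begin{enumerate}[(a)]
\item For $n\ge n_0(c_0)$ and all $1\le c\le c_0$,
\[
\Pr\left(|\vL_{c,n}-\vf(c)n|\ge n^{1-1/105}\right)\le e^{-\sqrt n}.
\]
\item For every constant $c>1$, $\vL_{c,n}/n\to\vf(c)$ a.s.
\end{enumerate}
Both statements also hold for the length of the longest path, and for the largest number of vertices that can be covered by vertex disjoint cycles.
\end{theorem}

The formula can be expanded at both ends of the range.

\begin{corollary}\label{cor}
\begin{enumerate}[(a)]
\item $\vf(c)>0$ for $c>1$, and $\vf(1+\e)=2\e^2+O(\e^3)$ as $\e\downarrow0$. Hence if $n^{-1/211}\le\e=o(1)$ then w.h.p.\ $\vL_{1+\e,n}=(2+o(1))\e^2n$.
\item As $c\to\infty$,
\[
\vf(c)=1-2e^{-c}-(c^2+2c-1)e^{-2c}-\left(c^4+\tfrac53c^3-2c\right)e^{-3c}+O\big(c^{O(1)}e^{-4c}\big).
\]
\end{enumerate}
\end{corollary}

Corollary 1.2 in the January 2020 version of \cite{AF2} has second coefficient $c^2+2c$ and remainder $O(c^3e^{-3c})$. Part (b) corrects both and adds a term. We have not optimized the exponent $1/105$, and part (a) does not cover the whole range $\e\gg n^{-1/3}$.

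Several of our tools are borrowed. The upper bound on $\E W$ uses interpolation (see Bayati, Gamarnik and Tetali \cite{BGT}). The path is chosen adaptively, as in Barbier and Macris \cite{BM}, and we take the Hamilton--Jacobi point of view of Mourrat \cite{Mo}. The lower bound follows the scheme of Aizenman, Sims and Starr \cite{ASS}. Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{CEGHR} combined interpolation, this scheme and a random perturbation to find the rank of a sparse matrix. If $m$ is replaced by $1$ then $W$ is a bipartite matching number, and \eqref{fm} below is the Karp--Sipser formula \cite{KS,BLS}.

Theorem \ref{th1} is proved in Section \ref{sec2}, Theorem \ref{limit} in Section \ref{sec3}, and Corollary \ref{cor} in the appendix.

\subsection{Structure of optimal height functions}
We need a little more generality. In a \emph{marked} digraph $G$ each vertex $v$ has a \emph{floor} $\lambda(v)$ and a \emph{ceiling} $\mu(v)$ in $\{0,\dots,m\}$, and height functions must also satisfy $h^-(v)\ge\lambda(v)$ and $h^+(v)\le\mu(v)$. Unmarked digraphs have $\lambda\equiv0$ and $\mu\equiv m$. The choice $h^-\equiv m$, $h^+\equiv0$ is always allowed. We write $\wedge,\vee$ for the coordinatewise minimum and maximum. As $x\mapsto(1+x)_+$ is convex,
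\begin{equation}\label{sub}
\cost(h\wedge h')+\cost(h\vee h')\le\cost(h)+\cost(h').
\end{equation}
The next two lemmas are instances of standard facts about submodular minimization (Topkis \cite{T}, Murota \cite{Mu}). We include their proofs.

\begin{lemma}\label{lattice}
Let $G,G'$ be markings of the same digraph with $\lambda\le\lambda'$ and $\mu\le\mu'$. If $h$ is optimal for $G$ and $h'$ is optimal for $G'$, then $h\wedge h'$ is optimal for $G$ and $h\vee h'$ is optimal for $G'$.
\end{lemma}
\begin{proof}
They are height functions of $G$ and $G'$ respectively. By \eqref{sub} their total cost is at most $W(G)+W(G')$.
\end{proof}

Taking $G'=G$ shows that there are a least and a greatest optimal height function, $\hmin$ and $\hmax$. Define
\[
\alpha(v)=\hmin^+(v),\qquad\beta(v)=\hmax^-(v).
\]
By Lemma \ref{lattice}, $\alpha$ and $\beta$ are nondecreasing functions of the floors and ceilings. Below, $\1_S$ is the indicator of a set $S$ of coordinates.

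\begin{lemma}\label{levels}
Let $h$ be a height function of $G$.
\begin{enumerate}[(a)]
\item $h=\hmin$ if and only if every height function $h+\1_S$ costs at least as much as $h$, and every height function $h-\1_S$ with $S\ne\emptyset$ costs strictly more.
\item For all vertices $u,v$,
\[
\cost(h)\ge W(G)+(\alpha(u)-h^+(u))_++(h^-(v)-\beta(v))_+.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For height functions $h,h'$ and $l\ge1$, put $h_l=h+\1_{\{h'-h\ge l\}}$ and $h_{-l}=h-\1_{\{h'-h\le-l\}}$. The increments $h_l-h$, $l\ne0$, add up to $h'-h$. Each is obtained by applying a nondecreasing function that vanishes at $0$ to the coordinates of $h'-h$. Now fix a coordinate, or a difference of two coordinates. The changes that the various $h_l$ make to it have a common sign, and they add up to the change made by $h'$. Thus every $h_l$ satisfies all the constraints, and by convexity
\begin{equation}\label{decomp}
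\cost(h')-\cost(h)\ge\sum_{l\ne0}\big(\cost(h_l)-\cost(h)\big).
\end{equation}
Under the condition in (a) this gives $\cost(h')\ge\cost(h)$, with strict inequality unless $h'\ge h$. So $h=\hmin$. The converse is clear.

For (b), apply \eqref{decomp} to the pair $(\hmax,h\vee\hmax)$. All summands are nonnegative. Those with $1\le l\le h^-(v)-\beta(v)$ are at least $1$, by the maximality of $\hmax$. Hence $\cost(h\vee\hmax)\ge W(G)+(h^-(v)-\beta(v))_+$. In the same way, the pair $(\hmin,h\wedge\hmax)$ gives $\cost(h\wedge\hmax)\ge W(G)+(\alpha(u)-h^+(u))_+$. Add these and use \eqref{sub}.
\end{proof}

Call a pair $(A,B)$ of vertex sets \emph{compatible} if some optimal $h$ has $h^+=\alpha$ on $A$ and $h^-=\beta$ on $B$. We use the same word for pairs of single vertices.

\begin{lemma}\label{local}
Let $G$ be a marked digraph.
\begin{enumerate}[(a)]
\item Replacing $\lambda(v)$ by $\max\{\lambda(v),j\}$ increases $W$ by exactly $(j-\beta(v))_+$. Doing this at several vertices increases $W$ by at most the sum of these amounts. The same holds for replacing $\mu(v)$ by $\min\{\mu(v),j\}$, with the amount $(\alpha(v)-j)_+$.
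\item Adding an edge $(u,v)$ increases $W$ by between $0$ and $m$. If $(u,v)$ is compatible, the increase is at most $(\alpha(u)-\beta(v))_+$.
\item Add a marked vertex $w$ with in-neighborhood $A$ and out-neighborhood $B$ in $G$, and put
\[
i=\max\big(\{\lambda(w)\}\cup\alpha(A)\big),\qquad j=\min\big(\{\mu(w)\}\cup\beta(B)\big).
\]
Then $(1+i-j)_+\le W(G+w)-W(G)\le m+1$. If $(A,B)$ is compatible, then $\alpha(w)=\min\{i+1,j\}$ in $G+w$.
\item If setting the ceilings on $A$ to $0$ leaves $\beta$ unchanged on $B$, then $(A,B)$ is compatible.
\end{enumerate}
\end{lemma}
\begin{proof}
Raising a coordinate $h^-(v)$, or lowering a coordinate $h^+(v)$, violates no constraint and costs at most the size of the change. Doing this to $\hmax$, to $\hmin$, or to a witness of compatibility gives the upper bounds in (a) and (b). The lower bounds in (a) follow from Lemma \ref{levels}(b).

The upper bound in (c) comes from $h^-(w)=m$, $h^+(w)=0$. Suppose that a height function of $G+w$ has $h^-(w)=p$ and $h^+(w)=q$. By Lemma \ref{levels}(b), its cost exceeds $W(G)$ by at least
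\[
(i-p)_++(1+p-q)_++(q-j)_+\ge(1+i-q)_++(q-j)_+\ge(1+i-j)_+.
\]
The last inequality is strict if $q<\min\{i+1,j\}$. If $(A,B)$ is compatible, extend a witness by $p=i$ and $q=\min\{i+1,j\}$. This attains the lower bound, and (c) follows.

For (d), let $h'$ be the greatest optimal height function after the change. By Lemma \ref{lattice}, $h'\vee\hmin$ is optimal for $G$. It is the required witness.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec2}
In this section digraphs are unmarked and may have loops, which count as cycles. A \emph{packing} $F$ is a union of vertex disjoint cycles and paths, where a single vertex is a path. It has $\operatorname{pa}(F)=|V(F)|-|E(F)|$ paths, and its \emph{value} is $|V(F)|-m\operatorname{pa}(F)$. Part (a) of the theorem is contained in the next lemma.

\begin{lemma}\label{dual}
$W(D)$ is the maximum value of a packing in $D$. If $h$ is optimal, then a packing of maximum value covers every $v$ with $h^-(v)\ge h^+(v)$.
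\end{lemma}
\begin{proof}
The sum of $h^-(v)-h^+(v)$ is at least $0$ along a cycle and at least $-m$ along a path. So the value of $F$ is at most the contribution of $V(F)$ to $\cost(h)$. Both claims will follow once we find a packing of value at least $W(D)$.

Consider the network flow problem of maximizing $\sum_v(\xi_v-m\xi_v^{\rm out})$ over nonnegative variables with
\[
\xi_v=\xi_v^{\rm in}+\sum_{(u,v)\in E(D)}\xi_{uv}=\xi_v^{\rm out}+\sum_{(v,w)\in E(D)}\xi_{vw},\qquad \xi_v\le1.
\]
Its integer solutions are the packings. The dual problem minimizes $\cost(h)$ subject to $h^-\ge0$, $h^+\le m$ and the edge constraints. By total unimodularity, both problems have integer optimal solutions, and these have the same value. Truncating the dual solution to $[0,m]$ preserves the constraints and does not increase its cost.
\end{proof}

An optimal packing might consist of many short cycles. We avoid this by permuting the heads of the edges at random. This device is familiar for spanning cycle covers (see the appendix of \cite{AF2}). Here the permutation must also preserve $\hmin$. Let $Q(D)$ be the maximum number of vertex disjoint paths in $D$ that have $m$ vertices each.

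\begin{lemma}\label{few}
$m\,\E Q(D_{n,p})\ge\E W(D_{n,p})-m(m+1)^2(1+\log n)$.
\end{lemma}
\begin{proof}
Obtain $D$ from $D_{n,p}$ by adding each loop independently with probability $p$. This does not change $Q$ and does not decrease $W$. Let $h=\hmin(D)$. Call the nonempty sets $\{v:h^-(v)=i,\ h^+(v)=j\}$ with $i\ge j$ \emph{classes}. Let $\Gamma_h$ be the group of permutations of $[n]$ that preserve each class and fix all other vertices. For $\pi\in\Gamma_h$, let $D^\pi$ have the edges $(u,\pi(v))$, $(u,v)\in E(D)$.

We claim that $\hmin(D^\pi)=h$. The map $(h_1^-,h_1^+)\mapsto(h_1^-\circ\pi,h_1^+)$ is a bijection from the height functions of $D^\pi$ to those of $D$. It permutes coordinates and fixes $h$. If $h_1=h\pm\1_S$, then $1+h_1^-(v')-h_1^+(v)\ge0$ whenever $v,v'$ lie in the same class. So the positive parts in the cost can be dropped on each class, and the map preserves the cost of such an $h_1$. The claim now follows from Lemma \ref{levels}(a).

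Thus $\Gamma_h$ acts on the digraphs with $\hmin=h$, and it preserves their numbers of edges. Given $D$, choose $\pi$ uniformly from $\Gamma_h$. Then $D^\pi$ has the same distribution as $D$.

Let $F$ be a packing of maximum value in $D$, chosen before $\pi$. It covers all classes, by Lemma \ref{dual}. So $F^\pi$ is a packing in $D^\pi$ with the same vertex set and the same number of edges, and its value is $W(D)$. Let $Z$ be its number of cycles. Cutting a component into $m$-vertex paths wastes fewer than $m$ vertices, so
\[
mQ(D^\pi)\ge W(D)-mZ.
\]

Every cycle of $F^\pi$ meets a class, as otherwise $h^-$ would increase strictly all the way round it. Fix a class $K$, and condition on $D$ and on $\pi$ outside $K$. Starting from $v\in K$, follow $F^\pi$ until we first reach an edge $(u,\pi(w))$ with $w\in K$. If this happens, put $\sigma(v)=w$. The partial map $\sigma$ is injective and does not depend on $\pi|_K$. Extend it to a permutation of $K$. Distinct cycles of $F^\pi$ that meet $K$ give distinct cycles of $\pi\circ\sigma$, which is a uniform permutation of $K$. Their expected number is therefore at most $1+\log n$. There are at most $(m+1)^2$ classes, so $\E Z\le(m+1)^2(1+\log n)$.
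\end{proof}

We can now prove part (b). Let $d=\lceil n/\omega^9\rceil$ and $Q=Q(D_{n,c/n})$. Changing the edges at one vertex changes $Q$ by at most $1$. By Azuma's inequality and Lemma \ref{few}, with probability at least $1-e^{-d^2/2n}=1-o(e^{-\sqrt n})$,
\begin{equation}\label{Q}
mQ\ge m(\E Q-d)\ge\E W(D_{n,c/n})-O(n/\omega).
\end{equation}
Fix $Q$ disjoint $m$-vertex paths and add an independent copy of $D_{n,\zeta/n}$. The union can be coupled to lie in $D_{n,(c+\zeta)/n}$. Form an auxiliary digraph whose vertices are the paths. It has an edge $(P,P')$ if a new edge goes from one of the last $\omega^7$ vertices of $P$ to one of the first $\omega^7$ vertices of $P'$. The probability that there are disjoint $d$-sets of paths with no auxiliary edge from the first set to the second is at most
\[
n^{2d}\exp\{-\zeta d^2\omega^{14}/n\}\le n^{-d}.
\]
Suppose that there are no such sets. We may assume that $Q\ge4d$, since otherwise \eqref{Q} makes (b) trivial.

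We use the depth first search argument of Ben-Eliezer, Krivelevich and Sudakov \cite{BKS}. Search the auxiliary digraph until the sets of finished and unvisited vertices have equal size. No edge goes from the former to the latter, so both have size less than $d$. The stack is then a path with more than $Q-2d$ vertices. An edge from its last $d$ vertices to its first $d$ vertices closes a cycle of length at least $Q-4d$. This gives a cycle in $D_{n,(c+\zeta)/n}$ of length at least
\[
(Q-4d)(m-2\omega^7)\ge mQ-O(n/\omega).
\]
Together with \eqref{Q}, this proves Theorem \ref{th1}. \qed

\section{Proof of Theorem \ref{limit}}\label{sec3}
With the conventions $z_0=\infty$, $g(\infty)=1$ and $z_{m+1}=0$, define
\begin{equation}\label{fm}
f_m(c)=\min\left\{\sum_{k=1}^{m+1}H(z_k,g(z_{k-1})):\ 1\ge z_1\ge\dots\ge z_m\ge0\right\}.
\end{equation}
The last summand is $g(z_m)$. Taking $z_1=\dots=z_m=0$ shows that $f_m\le1$. We call the sums in \eqref{f} and \eqref{fm} the \emph{weight} of the sequence.

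\begin{lemma}\label{analytic}
For $1/2\le c\le c'$,
\[
0\le\sqrt{f_m(c)}-\sqrt{\vf(c)}\le\sqrt{2/m},\qquad
0\le\sqrt{f_m(c')}-\sqrt{f_m(c)}\le\sqrt{2m}\,(c'-c).
\]
\end{lemma}
\begin{proof}
For $a>x$ we have
\begin{equation}\label{quad}
H(x,a)=\int_x^a(1-x/u)\,du\ge\frac{(a-x)^2}{2a},
\end{equation}
and so $0\le\partial_a\sqrt{H(x,a)}\le(2a)^{-1/2}$. Therefore
\begin{equation}\label{root}
0\le\sqrt{H(x,a')}-\sqrt{H(x,a)}\le\sqrt2\,(\sqrt{a'}-\sqrt a)\qquad\text{for }a\le a'.
\end{equation}
Changing $c$ to $c'$ multiplies each $g(z)$ by a factor between $1$ and $c'/c$, so it increases $\sqrt{g(z)}$ by at most $c'-c$. The second assertion follows from \eqref{root} and Minkowski's inequality.

Replace every $z_k$ in \eqref{fm}, including $z_0$, by $\min\{z_k,\theta\}$. Summands with $z_k\ge\theta$ become $0$ and the others do not increase. Hence $\vf\le f_m$.

Conversely, fix $\gamma>0$. Take a nearly optimal sequence in \eqref{f}, and put a long initial segment of $\infty,1,g(1),g(g(1)),\dots$ in front of it. These iterates decrease to $\theta$ and the steps between them have weight $0$. So we obtain a sequence $\infty=z_0\ge z_1\ge\dots\ge z_\ell=0$ of weight at most $\vf+\gamma$. Split $[0,1]$ into $m$ equal intervals, and group the indices $k<\ell$ by the interval that contains $\sqrt{g(z_k)}$. Keep only $\ell$ and the first index of each group. If $i<j$ are consecutive kept indices, then $j-1$ is in the group of $i$, and \eqref{root} gives
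\[
\sqrt{H(z_j,g(z_i))}\le\sqrt{H(z_j,g(z_{j-1}))}+\sqrt2/m.
\]
At most $m$ steps remain. Pad with zeros and apply Minkowski's inequality to get $\sqrt{f_m}\le(\vf+\gamma)^{1/2}+\sqrt{2/m}$.
\end{proof}

This proof works for every positive integer $m$. So $\vf$ is a uniform limit of continuous functions, and is continuous. In Sections \ref{model}--\ref{lower} we prove the following.

\begin{lemma}\label{mean}
For $1/2\le c\le c_0$ we have $\E W(D_{n,c/n})=f_m(c)n+O(m^2n^{5/6})$.
\end{lemma}

Assume this for now, and note that $m^2n^{5/6}=O(n^{77/78})=O(n/\omega)$. By Lemma \ref{local}(c), changing the edges at one vertex changes $W$ by at most $m+1$. Theorem \ref{th1}(a), Azuma's inequality and Lemmas \ref{analytic} and \ref{mean} show that, with probability $1-o(e^{-\sqrt n})$,
\[
\vL_{c,n}\le W(D_{n,c/n})\le\E W(D_{n,c/n})+n/\omega\le\vf(c)n+O(n/\omega).
\]
Next apply Theorem \ref{th1}(b) at $c-\zeta$. With probability $1-o(e^{-\sqrt n})$,
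\[
\vL_{c,n}\ge f_m(c-\zeta)n-O(n/\omega)\ge\vf(c)n-O(\sqrt m\,\zeta n+n/\omega)=\vf(c)n-O\left(\frac{n\log n}{\omega}\right).
\]
This proves (a), and (b) follows from the Borel--Cantelli lemma. The longest path and the largest union of disjoint cycles both have between $\vL_{c,n}$ and $W+m$ vertices, which gives the last assertion of the theorem.

\subsection{A Poisson model}\label{model}
Let $\sqrt n\le\nu\le n$ and $0\le t\le c_0$ be real, and let $s,r\in[0,\infty)^m$. We define a random marked digraph $G$, with all choices independent.
\begin{itemize}
\item The number $N$ of vertices is $\mathrm{Po}(\nu)$.
\item Each ordered pair of distinct vertices receives $\mathrm{Po}(t/\nu)$ edges. Parallel edges are identified.
\item For each $j\in[m]$, each vertex receives $\mathrm{Po}(s_j)$ demands that its floor be at least $j$, and $\mathrm{Po}(r_j)$ demands that its ceiling be at most $j-1$. It takes the lowest floor and the highest ceiling that meet its demands.
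\end{itemize}
We also use the coordinates $a_k=\sum_{j\ge k}s_j$ and $b_k=\sum_{j\le k}r_j$. Thus $\Pr(\lambda(v)<k)=e^{-a_k}$ and $\Pr(\mu(v)\ge k)=e^{-b_k}$. For $k\in[m]$ put
\[
\phi=\frac{\E W(G)}\nu,\quad X_k=\frac{|\{v:\alpha(v)\ge k\}|}\nu,\quad Y_k=\frac{|\{v:\beta(v)<k\}|}\nu,
\]
and let $x_k=\E X_k$ and $y_k=\E Y_k$. From the definitions and the monotonicity of $\alpha$ and $\beta$ we have:
\begin{description}
\item[P1] $1\ge x_1\ge\dots\ge x_m\ge0$ and $0\le y_1\le\dots\le y_m\le1$.
\item[P2] Each $x_k$ is nondecreasing in every $s_j$ and nonincreasing in every $r_j$. The reverse holds for each $y_k$.
\end{description}

We differentiate by the rule $\frac d{d\rho}\E F(\mathrm{Po}(\rho))=\E[F(\mathrm{Po}(\rho)+1)-F(\mathrm{Po}(\rho))]$. Given $N$, this rule bounds the derivatives of any fixed order by a polynomial in $N$. So $\phi,x_k,y_k$ are smooth up to the boundary of the parameter range, and for fixed $n$ their derivatives are bounded. Lemma \ref{local}(a) gives
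\begin{equation}\label{deriv}
\frac{\partial\phi}{\partial s_j}=\sum_{k\le j}y_k,\quad
\frac{\partial\phi}{\partial r_j}=\sum_{k\ge j}x_k,\qquad\text{that is,}\qquad
\frac{\partial\phi}{\partial a_k}=y_k,\quad\frac{\partial\phi}{\partial b_k}=x_k.
\end{equation}

We obtain concentration of $X_k$ and $Y_k$ by perturbing the parameters. Let
\[
\delta=n^{-1/6},\qquad\eta=\delta^{-1/2}\nu^{-1/4}\ge\max\{\delta,\ \nu^{-1/2},\ (\nu\delta)^{-1}\}.
\]
For a function $\psi$ of the parameters, let $\av\psi$ be its average when independent uniform $[0,\delta]$ variables are added to the $2m$ coordinates $s_j,r_j$. By \eqref{deriv},
\begin{equation}\label{close}
|\av\phi-\phi|\le2m^2\delta.
\end{equation}
Suppose that $\psi$ takes values in $[0,m]$ and is monotone in one of these coordinates. Write $\psi^\tau$ for its value when that coordinate is increased by $\tau$, and $\psi'$ for its derivative in that coordinate. Integrating over that coordinate first gives
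\begin{equation}\label{shift}
\av{|\psi^\tau-\psi|}\le m\tau/\delta,\qquad\av{|\psi'|}\le m/\delta.
\end{equation}

Finally, add one more vertex $w$ to $G$, with edges and marks drawn as in the model. Let $A$ and $B$ be its in- and out-neighborhoods. Let $\kappa$ be the probability that $(A,B)$ is not compatible in $G$.

\begin{lemma}\label{pert}
Uniformly in $\nu,t,s,r$ and $k$:
\begin{enumerate}[(a)]
\item $\av{\E|X_k-x_k|}+\av{\E|Y_k-y_k|}=O(m\eta)$.
\item $\av{\partial\phi/\partial t}\le\sum_{k=1}^m\av{x_ky_k}+O(m^2\eta)$.
\item $\av\kappa=O(m\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma \ref{local}(c) and vertex exposure, $\operatorname{Var}(W\mid N)\le(m+1)^2N$. Also $\E(W\mid N)$ is $(m+1)$-Lipschitz in $N$. So $\operatorname{Var}W=O(m^2\nu)$.

Fix $j$, and let $U=Y_1+\dots+Y_j$, $\psi=\E U$ and $\tau=\delta\eta$. Obtain $G'$ from $G$ by adding independent demands so that $s_j$ grows by $\tau$, and put
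\[
Z=\frac{\E(W(G')-W(G)\mid G)}{\nu\tau}.
\]
Lemma \ref{local}(a) gives $Z\le U$. By \eqref{deriv} and {\bf P2}, $\E Z=(\phi^\tau-\phi)/\tau\ge\psi^\tau$. The variance bound, applied to $G$ and to $G'$, gives $\E|Z-\E Z|=O(m/(\tau\sqrt\nu))=O(m\eta)$. Therefore
\[
\E|U-\E U|\le\E|Z-\E Z|+2\E(U-Z)\le O(m\eta)+2(\psi-\psi^\tau).
\]
By \eqref{shift}, the average of this is $O(m\eta)$. Each $Y_k$ is a difference of two such sums $U$. For $X_k$, use $U=X_j+\dots+X_m$ and increase $r_j$ instead.

(b) We have $\partial\phi/\partial t=\nu^{-2}\,\E\sum_{u\ne v}(W(G+(u,v))-W(G))$. By Lemma \ref{local}(b), the compatible pairs contribute at most
\[
\nu^{-2}\,\E\sum_{u,v}(\alpha(u)-\beta(v))_+=\sum_{k=1}^m\E (X_kY_k).
\]
Since $0\le X_k,Y_k\le N/\nu$,
\[
\E (X_kY_k)-x_ky_k=\E (X_k(Y_k-y_k))\le\E|Y_k-y_k|+O(\nu^{-1/2}),
\]
and we can apply (a).

For the remaining pairs, let $\psi=y_1+\dots+y_m=\nu^{-1}\E\sum_v(m-\beta(v))$. Setting the ceiling of $u$ to $0$ increases no value of $\beta$. By Lemma \ref{local}(d), it decreases $\beta(v)$ whenever $(u,v)$ is not compatible. So the expected number of such pairs is at most $\nu\,\partial\psi/\partial r_1$. Each increases $W$ by at most $m$. By \eqref{shift}, their average contribution is at most $m^2/(\nu\delta)\le m^2\eta$.

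(c) Keep the same $\psi$. Setting the ceilings on $A$ to $0$ produces the model with $r_1$ increased by $t/\nu$. The expected number of vertices at which $\beta$ changes is then at most $\nu(\psi^{t/\nu}-\psi)$. Given $G$ and $A$, each of them lies in $B$ with probability at most $t/\nu$. Lemma \ref{local}(d) and \eqref{shift} give $\av\kappa\le t^2m/(\nu\delta)$.
\end{proof}

Let $\phi_0$ be the value of $\phi$ at $\nu=n$, $t=c$, $s=r=0$. We can pass from this model to $D_{n,c/n}$ by adding or deleting $O(\sqrt n)$ vertices and then adding $O(1)$ edges, in expectation. So Lemma \ref{local} gives $\E W(D_{n,c/n})=n\phi_0+O(m\sqrt n)$. To prove Lemma \ref{mean} it remains to show that
\begin{equation}\label{goal}
\phi_0=f_m(c)+O(m^2n^{-1/6}).
\end{equation}
In both directions we use the identity
\begin{equation}\label{count}
(1+i-j)_+=\sum_{k=1}^{m+1}\1_{\{i\ge k-1\}}\1_{\{j<k\}},\qquad i,j\in\{0,\dots,m\}.
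\end{equation}

\subsection{The upper bound in \eqref{goal}}
Take $\nu=n$, so that $\eta=n^{-1/6}$, and regard $\Phi=\av\phi$ as a function of $(t,a,b)$. Harris's inequality \cite{H} says that an increasing and a decreasing function of independent real random variables have nonpositive covariance. By {\bf P2} it applies to $x_k$ and $y_k$ as functions of the perturbed variables $s_j$ and $-r_j$. Hence $\av{x_ky_k}\le\av{x_k}\av{y_k}$, and Lemma \ref{pert}(b) gives, at every point $(t,a,b)$,
\begin{equation}\label{HJ}
\frac{\partial\Phi}{\partial t}\le\sum_{k=1}^m\av{x_k}\av{y_k}+O(m^2\eta).
\end{equation}

Let $z=(z_1,\dots,z_m)$ attain the minimum in \eqref{fm}. For $0\le\sigma\le c$ we follow the curve
\[
t=c-\sigma,\qquad a=\sigma z,\qquad\frac{db_k}{d\sigma}=\av{y_k}(t,a,b),\qquad b(0)=0.
\]
The vector field $\av y$ is bounded and Lipschitz. By {\bf P1} it takes values in the cone $\{0\le b_1\le\dots\le b_m\}$ of allowed values of $b$. So Picard iteration stays in this cone and gives a solution on $[0,c]$. Along the curve, \eqref{deriv} and \eqref{HJ} give
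\[
\frac{d\Phi}{d\sigma}=-\frac{\partial\Phi}{\partial t}+\sum_kz_k\av{y_k}+\sum_k\av{x_k}\av{y_k}\ge\sum_kz_k\frac{db_k}{d\sigma}-O(m^2\eta).
\]
Now write $b=b(c)$. Then
\begin{align}
\phi_0&\le\phi(0,cz,b)-\sum_{k=1}^mz_kb_k+O(m^2\eta)\nonumber\\
&=\sum_{k=1}^m\left(g(z_{k-1})(1-e^{-b_k})-z_kb_k\right)+g(z_m)+O(m^2\eta)\label{up}\\
&\le f_m(c)+O(m^2\eta).\nonumber
\end{align}
{\bf Explanation for \eqref{up}:} The first line comes from integrating along the curve and using \eqref{close} at both ends. At $t=0$ there are no edges, so each vertex $v$ contributes $(1+\lambda(v)-\mu(v))_+$ to $W$. Its floor and ceiling are independent, and \eqref{count} gives the second line. The third line follows from \eqref{H}.

\subsection{The lower bound in \eqref{goal}}\label{lower}
Now fix $t=c$ and let $\nu$ vary, with $m$ and $\delta$ unchanged. All averages are based at $s=r=0$, so that $a_k,b_k\le m\delta$ inside them. Increasing $\nu$ adds vertices and lowers the edge rate $c/\nu$. Thus
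\begin{equation}\label{grow}
\frac d{d\nu}(\nu\phi)=\E\big(W(G+w)-W(G)\big)-c\,\frac{\partial\phi}{\partial t}.
\end{equation}
Let $i,j$ be as in Lemma \ref{local}(c) for the new vertex $w$. Given $G$ they are independent, and for $k\in[m]$,
\[
\Pr(i\ge k\mid G)=1-e^{-a_k-cX_k},\qquad\Pr(j\ge k\mid G)=e^{-b_k-cY_k}.
\]
By Lemma \ref{pert}(a), these differ from $g(x_k)$ and $e^{-cy_k}$ by $O(m\eta)$ in the norm $\av{\E|\cdot|}$. Put $x_0=\infty$. Lemma \ref{local}(c) and \eqref{count} bound the first term on the right of \eqref{grow}, and Lemma \ref{pert}(b) bounds the second. We obtain
\begin{equation}\label{low}
\frac d{d\nu}\av{\nu\phi}\ge\av{\sum_{k=1}^m\big(g(x_{k-1})(1-e^{-cy_k})-cx_ky_k\big)+g(x_m)}-O(m^2\eta).
\end{equation}

We next show that $b=cy_k$ nearly attains the supremum that defines $H(x_k,g(x_{k-1}))$. The vertices are exchangeable and $\ell\,\Pr(N=\ell)=\nu\,\Pr(N=\ell-1)$. So $x_k$ is exactly the probability that $\alpha(w)\ge k$ in $G+w$. By Lemma \ref{local}(c), this differs from $\Pr(i\ge k-1,\ j\ge k)$ by at most $\kappa$. Lemma \ref{pert} therefore gives
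\[
\av{\left|x_k-g(x_{k-1})e^{-cy_k}\right|}=O(m\eta).
\]
Put $\xi_k=x_ke^{cy_k}$. As $e^{cy_k}\le e^{c_0}$, we have $\av{|\xi_k-g(x_{k-1})|}=O(m\eta)$. By the remark after \eqref{H},
\[
\xi_k(1-e^{-cy_k})-cx_ky_k=H(x_k,\xi_k).
\]
Each side is a $1$-Lipschitz function of $\xi_k$ when $x_k,y_k$ are held fixed. So we may replace $\xi_k$ by $g(x_{k-1})$ on both sides, with average error $O(m\eta)$. Substituting in \eqref{low} and using {\bf P1},
\[
\frac d{d\nu}\av{\nu\phi}\ge\av{\sum_{k=1}^mH(x_k,g(x_{k-1}))+g(x_m)}-O(m^2\eta)\ge f_m(c)-O(m^2\eta).
\]
Integrate over $\sqrt n\le\nu\le n$. Since $\int\eta\,d\nu=O(n^{5/6})$ and $\phi\ge0$, \eqref{close} gives $\phi_0\ge f_m(c)-O(m^2n^{-1/6})$. This proves \eqref{goal}, and with it Lemma \ref{mean} and Theorem \ref{limit}. \qed

\appendix
\section{Proof of Corollary \ref{cor}}
\subsection{$c$ close to $1$}
Let $c>1$. For $0<x<\theta$, define $b(x)>0$ by
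\[
\frac{b(x)}{1-e^{-b(x)}}=\frac{g(x)}x.
\]
The function $b$ is decreasing and extends continuously to $[0,\theta]$. We claim that
\begin{equation}\label{two}
\int_0^\theta g'(u)(1-e^{-b(u)})\,du\le\vf(c)\le\int_0^\theta b(u)\,du.
\end{equation}
For $x'\le x\le\theta$, taking $b=b(x')$ in \eqref{H} gives
\[
H(x',g(x))\ge(g(x)-g(x'))(1-e^{-b(x')})\ge\int_{x'}^xg'(u)(1-e^{-b(u)})\,du.
\]
Summing over the steps gives the lower bound in \eqref{two}, and in particular $\vf(c)>0$.

For the upper bound, take $x_1$ just below $\theta$ and put
\[
x_{k+1}=g(x_k)e^{-b(x_k)}=\frac{x_kb(x_k)}{e^{b(x_k)}-1}.
\]
This sequence decreases to $0$, and $H(x_{k+1},g(x_k))=b(x_k)(x_k-x_{k+1})\le\int_{x_{k+1}}^{x_k}b(u)\,du$. The first step, from $\theta$ to $x_1$, and a final jump to $0$ can be given arbitrarily small weight. This proves \eqref{two}.

If $c=1+\e$ then $\theta=2\e+O(\e^2)$. Uniformly on $(0,\theta]$ we have $g'(u)=1+O(\e)$ and $g(u)/u=1+\e-u/2+O(\e^2)$, and hence $b(u)=2\e-u+O(\e^2)$. So both integrals in \eqref{two} equal $2\e^2+O(\e^3)$. The last assertion of (a) follows from Theorem \ref{limit}(a).

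\subsection{Large $c$}
Here asymptotic notation refers to $c\to\infty$, and $\tilde O$ hides a fixed power of $c$. Let $q=1-\theta=e^{-c\theta}$. We reduce \eqref{f} to a minimization over two variables.

Since $\vf\le\theta<1$, it is enough to consider sequences of weight at most $1$. Extend such a sequence by $\theta$'s on the left and zeros on the right. Shift the indices so that $x_0>3c^{-1}\log c\ge x_1$. The step from $x_0$ to $x_1$ has weight $1-o(1)$, so the two steps next to it have weight $o(1)$. By \eqref{quad}, this forces $x_0=1-o(1)$ and $cx_1=o(1)$.

\medskip
\noindent{\bf The steps up to $x_0$.} Let $\rho=g'(x_0)\le ce^{-c/2}$. For $k\le0$ we have $\theta-g(x_{k-1})\le\rho(\theta-x_{k-1})$. So \eqref{quad} and \eqref{root} give
\[
\sqrt{H(x_k,\theta)}\le\sqrt{H(x_k,g(x_{k-1}))}+2\rho\sqrt{H(x_{k-1},\theta)}.
\]
Iterating this and applying the Cauchy--Schwarz inequality,
\begin{equation}\label{head}
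\sum_{k\le0}H(x_k,g(x_{k-1}))\ge(1-4\rho^2)H(x_0,\theta).
\end{equation}

\noindent{\bf The remaining steps.} Let $J(x,a)=a-x+x\log(x/a)\ge0$, with no restriction $x<a$, and let $T(x,a)=J(x,a)-\theta(cx-g(x))$. We have $x_k\le g(x_{k-1})$ and $J(x,a)=J(x,qa)+\theta a-c\theta x$. Therefore
\begin{equation}\label{tail}
\sum_{k\ge1}H(x_k,g(x_{k-1}))=\theta g(x_0)+\sum_{k\ge1}T(x_k,qg(x_{k-1})).
\end{equation}
Moreover,
\begin{equation}\label{T}
T(x,a)\ge c^2x^2/2-100c^2a^2\qquad\text{for }x\le1/(2c),\ a\le q.
\end{equation}
{\bf Explanation for \eqref{T}:} We have $cx-g(x)\le c^2x^2/2$, which settles the case $x\le10a$. If $x>10a$, use $J(x,a)\ge x(\log(x/a)-1)$. This is at least $x$, and it is at least $cx/2$ when $x>c^{-2}$. In either case $J(x,a)\ge c^2x^2$.

\medskip
By \eqref{T}, the terms with $k\ge2$ on the right of \eqref{tail} add up to at least $-100c^4q^2x_1^2$. Let
\[
R(x_0,x_1)=H(x_0,\theta)+\theta g(x_0)+T(x_1,qg(x_0)).
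\]
Then \eqref{head} and \eqref{tail} show that the weight of our sequence is at least
\begin{equation}\label{R}
R(x_0,x_1)-4\rho^2H(x_0,\theta)-100c^4q^2x_1^2.
\end{equation}
Conversely, take any $\theta\ge x_0\ge x_1\ge0$. Continue the sequence $\theta,x_0,x_1$ by $x_k=qg(x_{k-1})$, and jump to $0$ after many steps. As $T(a,a)<0$ for $a>0$, \eqref{tail} gives $\vf\le R(x_0,x_1)$. In particular $\vf\le R(\theta,q\theta)<\theta^2$.

We may therefore assume that the weight is at most $\theta^2$. Put $d=\theta-x_0$. Then \eqref{R}, \eqref{quad} and \eqref{T} give
\[
0\ge d^2/3-\rho d+c^2x_1^2/3-100c^2q^2,
\]
so $d$ and $cx_1$ are $O(\rho+cq)$. Thus $cd=o(1)$, and $\rho=cqe^{cd}=O(cq)$. Both error terms in \eqref{R} are now $\tilde O(q^4)$. Hence
\[
\vf(c)=\min_{0\le d,x_1\le c^2q}R(\theta-d,x_1)+\tilde O(q^4).
\]

In this range $a=qg(\theta-d)=\theta q+\tilde O(q^3)$. The function $T(x_1,a)$ is convex in $x_1$, with derivative $\log(x_1/a)-\theta cg(x_1)$. Its minimum is at $x_1=a+\theta c^2a^2+\tilde O(q^3)$ and equals $-\Lambda+\tilde O(q^4)$, where
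\[
\Lambda=\tfrac12\theta^3c^2q^2+\left(\tfrac12c^4-\tfrac16c^3\right)q^3.
\]
The rest of $R$ is
\[
H(\theta-d,\theta)+\theta g(\theta-d)=\theta^2+\frac{d^2}{2\theta}+\frac{d^3}6-\theta q\left(cd+\frac{c^2d^2}2\right)+\tilde O(q^4).
\]
This is minimized at $d=\theta^2cq+\tilde O(q^2)$, where it equals $\theta^2-\Lambda+\tilde O(q^4)$. So $\vf(c)=\theta^2-2\Lambda+\tilde O(q^4)$. Finally, $q=e^{-c}e^{cq}$ gives $q=e^{-c}+ce^{-2c}+\frac32c^2e^{-3c}+\tilde O(e^{-4c})$. Substituting this and $\theta=1-q$ proves (b). \qed

\end{document}
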